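\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\vfi}{\varphi}
\newcommand{\ov}{\overline}
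\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Periodically forced Lorenz attractors]
{Robust exponential mixing for periodically forced Lorenz attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every diffeomorphism $C^3$ close to a time-$\tau$ map of the classical Lorenz flow has a \emph{topologically mixing attractor}, which supports a unique physical measure with \emph{exponential decay of correlations}. This applies to the period map of the Lorenz equations under any sufficiently small periodic forcing.
\end{abstract}

\keywords{discrete Lorenz attractor, periodic forcing, robust transitivity, physical measure, smooth stable foliation, non-integrability, virtual expansion}

\subjclass[2020]{37D30, 37A25, 37C40, 37D45}

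\maketitle

\tableofcontents

\section{Introduction}

A chaotic attractor can model a physical process only if its statistical description survives small changes of the equations. For uniformly hyperbolic attractors this is part of the theory of Sinai, Ruelle and Bowen; see \cite{BR}. Almost every nearby orbit is distributed according to one invariant measure, and this remains true after perturbation.

The basic example outside that theory is the attractor of the Lorenz equations \cite{Lo}
\begin{equation}\label{eq:lorenz}
\dot x=10(y-x),\qquad \dot y=28x-y-xz,\qquad \dot z=xy-\tfrac83z .
\end{equation}
Its geometric models come from \cite{ABS,GW}, and Tucker \cite{Tu} showed that \eqref{eq:lorenz} fits them. The attractor has a unique physical measure \cite{Tu,APPV}, which is mixing \cite{LMP} and depends continuously on the vector field; see \cite{Ar} and the references there. Ara\'ujo and Varandas \cite{AV} obtained exponential decay of correlations for an open set of geometric Lorenz flows. Ara\'ujo and Melbourne \cite{AM16}, building on \cite{AMV}, reached the classical parameters.

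In all these results the perturbed system is again an autonomous flow. The impulsive perturbations of \cite{GV,AB} also retain a return map to a cross-section. A periodic forcing, such as replacing $28$ by $28+\epsilon\sin t$, is different. Its period map is a three-dimensional diffeomorphism close to a time-$\tau$ map of the flow, and it has neither a flow direction nor a one-dimensional quotient.

Turaev and Shilnikov \cite{TS08} studied this problem of periodic perturbations. They showed that a chain transitive attractor persists, that all its orbits are unstable, and that it may be \emph{wild}, that is, may contain hyperbolic sets with persistent homoclinic tangencies. Such sets are now called \emph{discrete Lorenz attractors}, and they are also found in three-dimensional H\'enon maps \cite{GOST}. Chain transitivity concerns pseudo-orbits only, so their theory leaves the following open.

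\begin{question}\label{q:main}
Is the periodically forced Lorenz attractor transitive? Does it carry a unique physical measure, and how fast does this measure mix?
\end{question}

We know of no earlier answer for an open set of forcings. The usual criteria for physical measures \cite{BV,ABV} require the central Lyapunov exponents to have a definite sign, whereas here the zero exponent of the flow may move either way. Tsujii \cite{Ts05,Ts08} showed that transversality of unstable cones can replace the sign condition for surface endomorphisms and expanding semiflows; see also \cite{Zh}. The closest result to ours is due to Tsujii and Zhang \cite{TZ}. They prove exponential convergence to equilibrium and stable transitivity near the time-one map of a generic volume-preserving Anosov flow in dimension three. These works use an invariant cone field around a strong unstable direction. The equilibrium prevents a time-$\tau$ map of the Lorenz flow from having one.

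The aim of this paper is to answer Question~\ref{q:main} for \emph{every} small forcing of \eqref{eq:lorenz}. The attractor is topologically mixing, and it is the support of a unique physical measure, which mixes exponentially. We also obtain exponential loss of memory for forcings with arbitrary dependence on time.

We start from the key idea of \cite{AV}: strong dissipation makes the stable foliation smooth, robustly, and non-integrability can then be exploited on a smooth quotient. The first half of this idea does not need a flow. In \cite{AV} the second half goes through a roof function, which our maps lack. We convert non-integrability instead into an inequality for the first derivative of a single iterate, a form of Tsujii's \emph{virtual expansion} \cite{Ts23}. The conversion is an entropy argument. It combines Misiurewicz's proof of the variational principle \cite{Wa} with the mechanism of Ledrappier's invariance principle \cite{Le,TY}, and it needs no unstable cones. The idea of deducing transitivity from a uniform exponential rate is taken from \cite{TZ}, where it is credited to earlier work of Zhang.

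Our method has two limitations. The perturbations must be small in the $C^3$ topology, and the dissipation hypothesis (H1) below, which holds for \eqref{eq:lorenz}, excludes weakly dissipative geometric models.

\begin{conjecture}
Theorem~\ref{thm:A} holds without (H1), for perturbations that are small in a sufficiently high $C^r$ topology.
\end{conjecture}

\begin{question}
Do the wild spiral attractors of \cite{TS98} carry a unique physical measure with exponential decay of correlations?
\end{question}

Section~\ref{sec:statements} contains the definitions and the main results. In Section~\ref{sec:quotient} we build the quotient dynamics, and in Section~\ref{sec:virtual} we show that it is virtually expanding. The statistical properties follow in Section~\ref{sec:mixing}. Section~\ref{sec:lorenz} proves non-integrability and robust transitivity for Lorenz attractors.

\section{Setting and statement of results}\label{sec:statements}

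Let $X$ be a $C^4$ vector field on a closed Riemannian manifold $M$, with flow $X^t$. We write $\Leb$ for the volume and $\|\vfi\|_{\Lip}$ for the sum of the supremum norm and the Lipschitz constant of $\vfi$. Equations in $\RR^3$ are included by modifying them outside a large ball.

\subsection{Sectional-hyperbolic attracting sets}

An open set $U$ is a \emph{trapping region} if $X^t(\ov U)\subset U$ for all $t>0$. The attracting set $\Lambda=\bigcap_{t>0}X^t(U)$ is \emph{sectional-hyperbolic} if its equilibria are hyperbolic and there is an invariant dominated splitting $T_\Lambda M=E^s\oplus E^{cu}$ such that $E^s$ is uniformly contracted, $d:=\dim E^{cu}\ge2$, and the area of every plane in $E^{cu}$ grows at a uniform exponential rate.

The \emph{basin} of an invariant probability $\mu$ is the set of points whose empirical measures converge to $\mu$. The measure is \emph{physical} if its basin has positive volume. It is an \emph{SRB measure} if it has a positive Lyapunov exponent almost everywhere and absolutely continuous conditional measures on Pesin unstable manifolds.

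Let $\chi^+$ be the sum of the positive exponents. Ruelle's inequality says that $h_\mu\le\int\chi^+d\mu$. For a $C^2$ diffeomorphism, a measure with $\chi^+>0$ almost everywhere is SRB if and only if equality, known as Pesin's formula, holds \cite{LS,LY}. For flows these notions refer to the time-one map.

Suppose that a flow-invariant probability on $\Lambda$ gives no mass to equilibria. The flow direction has exponent zero, so sectional expansion makes the other $d-1$ exponents along $E^{cu}$ positive. Thus almost everywhere
\begin{equation}\label{eq:oseledets}
T_xM=E^s_x\oplus\RR X(x)\oplus E^u_x ,
\end{equation}
where $E^u$ is the measurable unstable bundle.

\subsection{Strong dissipation and non-integrability}

Our first two hypotheses are the following.
\begin{enumerate}
\item[(H1)] There are $t>0$ and $0<\delta<1$ such that, for all $x\in\Lambda$,
\[
\|DX^t|E^s_x\|\cdot\|(DX^t|E^{cu}_x)^{-1}\|\cdot\|DX^t|E^{cu}_x\|^{1+\delta}<1 .
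\]
\item[(H2)] The flow has exactly one SRB measure $\mu_0$ on $\Lambda$.
\end{enumerate}
The measure $\mu_0$ is ergodic for the flow, since its ergodic components are SRB.

Under (H1), $E^s$ extends to the tangent bundle of an invariant $C^{1+\delta}$ foliation of a neighborhood of $\ov U$; see \cite{AM17} and Proposition~\ref{pr:foliation}. By a \emph{leaf} we always mean a leaf of this stable foliation.

Put $\cN=TM/E^s$. The derivative of the holonomy along a leaf path from $x$ to $x'$ identifies $\cN_x$ with $\cN_{x'}$. The identification does not depend on the path, because the flow shrinks any loop in a leaf into a foliation box. Subspaces or covectors which correspond in this way are called \emph{parallel}. Two such objects on one leaf are parallel if and only if their images under the flow are.

\begin{definition}\label{def:integrable}
The measure $\mu_0$ is \emph{integrable} if there is a set $G$ of full measure such that $E^u_x$ and $E^u_{x'}$, viewed in $\cN$, are parallel whenever $x,x'\in G$ lie on the same leaf.
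\end{definition}

We may take $G$ flow-invariant, by replacing it with the set of $x$ such that $X^t(x)\in G$ for almost every $t$. The last hypothesis is:
\begin{enumerate}
\item[(H3)] The measure $\mu_0$ is not integrable.
\end{enumerate}

\subsection{Lorenz attractors}

\begin{definition}\label{def:lorenz}
A \emph{Lorenz attractor} is a transitive sectional-hyperbolic attracting set $\Lambda$ in a $3$-manifold with the following structure. It contains a single equilibrium $\sigma$, and $\dim W^u(\sigma)=1$. Every other orbit in $\Lambda$ meets a compact cross-section $\Sigma$, which is attracted to $\Lambda$. The weak stable leaves cut $\Sigma$ into segments $\Sigma_x$ through the points of a smooth transverse curve $c(x)$, $x\in[-1,1]$.

We require $\Sigma_0\subset W^s(\sigma)$. For $x\ne0$ the segment $\Sigma_x$ returns inside $\Sigma_{T(x)}$, after a time which tends to infinity as $x\to0$. The map $T$ satisfies:
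\begin{enumerate}
\item[(L1)] $T$ is $C^1$ and increasing on $[-1,0)$ and on $(0,1]$, with $T(0^\pm)=\mp1$ and $T(\pm1)\in(-1,1)$;
\item[(L2)] some iterate of $T$ is uniformly expanding, and $1/T'$ is H\"older on each branch and tends to $0$ at $0$;
\item[(L3)] the forward images of any open interval cover $(-1,1)$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rmk:classical}
These are the usual geometric Lorenz attractors with a locally eventually onto quotient map. We use three published facts.
\begin{enumerate}
\item The attractor of \eqref{eq:lorenz} is of this type, by Tucker's theorem \cite{Tu}. See \cite{LMP,HM,AMV} for this formulation and for the regularity of $T$.
\item It satisfies (H1) \cite{AMV,AM17}.
\item Every transitive sectional-hyperbolic attracting set in dimension three satisfies (H2) \cite{APPV}.
\end{enumerate}
\end{remark}

\subsection{Statement of results}

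For a diffeomorphism $f$ with $f(\ov U)\subset U$ we put $\Lambda_f=\bigcap_{n\ge0}f^n(U)$.

\begin{maintheorem}\label{thm:A}
Let $\Lambda$ be a Lorenz attractor satisfying (H1), with trapping region $U$, and let $\tau>0$. There are a neighborhood $\cU$ of $X^\tau$ in $\operatorname{Diff}^3(M)$ and constants $C>0$, $0<\theta<1$ such that every $f\in\cU$ has an invariant probability $\mu_f$ on $\Lambda_f$ with the following properties.
\begin{enumerate}
\item It is an SRB measure, and its basin contains Lebesgue almost every point of $U$.
\item For all Lipschitz functions $\vfi,\psi$ and all $n\ge0$,
\[
\Big|\int\vfi\cdot\psi\circ f^n\,d\mu_f-\int\vfi\,d\mu_f\int\psi\,d\mu_f\Big|\le C\theta^n\|\vfi\|_{\Lip}\|\psi\|_{\Lip}.
\]
If $\vfi$ vanishes outside $U$, then also
\begin{equation}\label{eq:equilibrium}
\Big|\int\vfi\cdot\psi\circ f^n\,d\Leb-\int\vfi\,d\Leb\int\psi\,d\mu_f\Big|\le C\theta^n\|\vfi\|_{\Lip}\|\psi\|_{\Lip}.
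\end{equation}
\item The map $f\mapsto\mu_f$ is weak$^*$ continuous.
\item The support of $\mu_f$ is $\Lambda_f$. In particular $f|\Lambda_f$ is topologically mixing.
\end{enumerate}
\end{maintheorem}

The statistical part is a case of a criterion that holds in any dimension.

\begin{maintheorem}\label{thm:B}
Items (1)--(3) of Theorem~\ref{thm:A} hold for every sectional-hyperbolic attracting set satisfying (H1)--(H3). Moreover, for each sequence $(f_n)_{n\in\ZZ}$ in $\cU$ there are probabilities $\mu^{(n)}$ with $(f_n)_*\mu^{(n)}=\mu^{(n+1)}$ such that, for $m<n$ and $\vfi,\psi$ as in \eqref{eq:equilibrium},
\[
\Big|\int\vfi\cdot\psi\circ f_{n-1}\circ\dots\circ f_m\,d\Leb-\int\vfi\,d\Leb\int\psi\,d\mu^{(n)}\Big|\le C\theta^{n-m}\|\vfi\|_{\Lip}\|\psi\|_{\Lip}.
\]
\end{maintheorem}

\begin{maincorollary}\label{cor:C}
Let $X$ be the vector field \eqref{eq:lorenz}, let $U$ be a trapping region for its attractor and let $\tau>0$. Consider $\dot\xi=X(\xi)+Y(t,\xi)$, where $t\mapsto Y(t,\cdot)\in C^3$ is continuous and $\sup_t\|Y(t,\cdot)\|_{C^3}$ is small enough. If $Y$ is $\tau$-periodic, the period map satisfies all the conclusions of Theorem~\ref{thm:A}. For any such $Y$, periodic or not, the loss of memory estimate of Theorem~\ref{thm:B} holds.
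\end{maincorollary}

To see this, note that the solution maps from time $n\tau$ to time $(n+1)\tau$ belong to $\cU$. The hypotheses are provided by Remark~\ref{rmk:classical} and Lemma~\ref{le:nonint}.

\subsection{Strategy of the proof}

There are four steps. First, (H1) gives a $C^{1+\delta}$ stable foliation for every map near $X^\tau$. Sliding along its leaves onto finitely many transversals defines a Markov chain in dimension $d$, with $C^{1+\delta}$ branches and smooth weights.

Second, we pull back a covector along all the inverse branches of the unperturbed chain, and show that it grows exponentially except on branches of exponentially small total weight. Otherwise the exceptional branches would equidistribute to $\mu_0$ with full entropy, and the covector would annihilate $E^u$. Since all branches share the same covector, $E^u$ would be independent of the past, against (H3).

Third, this growth gives a Lasota--Yorke inequality on a Sobolev space of small positive order. The inequality involves one iterate, so it persists. We deduce a uniform spectral gap and Theorem~\ref{thm:B}.

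Fourth, for a Lorenz attractor the unbounded return time forces (H3). We then show that the preimages of a hole in $\supp\mu_f$ would lose volume more slowly than \eqref{eq:equilibrium} allows.

\section{The perturbed map and its smooth quotient}\label{sec:quotient}

Until the end of Section~\ref{sec:mixing} we assume (H1)--(H3). We rescale time so that $\tau=1$ and put $g=X^1$. The bounded $C^3$ neighborhood $\cU$ of $g$ will be shrunk finitely many times. Constants denoted by $C$ are uniform over $\cU$, and $L>1$ is a Lipschitz constant for all maps in $\cU$ and their inverses.

\subsection{The stable foliation after perturbation}

The next statement uses only (H1).

\begin{proposition}\label{pr:foliation}
If $\cU$ is small, there is $\lambda<1$ such that every $f\in\cU$ maps $\ov U$ into $U$ and preserves a foliation of a fixed neighborhood of $\ov U$, whose tangent bundle satisfies $\|Df^n|E^s_f\|\le C\lambda^n$. The foliation charts are uniformly $C^{1+\delta}$ and converge in $C^1$ to those of $g$ as $f\to g$.

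For a sequence $(f_n)$ in $\cU$ there is one such foliation for each time $n$, sent by $f_n$ into the next one. The bounds and the convergence are uniform in $n$.
\end{proposition}

\begin{proof}
This is the section theorem of \cite{HPS}, applied as in \cite{AM17}. We recall the argument to show uniformity.

Fix a large $k$ and approximate $E^s,E^{cu}$ by smooth bundles $\tilde E^s,\tilde E^{cu}$ on a small trapping region. The graph transform $\Gamma$ of $(Df^k)^{-1}$ acts on sections $e$ of the unit ball bundle of $\operatorname{Hom}(\tilde E^s,\tilde E^{cu})$. It has the form $\Gamma e(x)=\Phi(x,e(f^kx))$, with $\Phi$ bounded in $C^2$. By (H1) and continuity, the Lipschitz constant of $\Phi(x,\cdot)$ is at most $\frac12\max\{1,\|Df^k_x\|\}^{-1-\delta}$ for all $f$ near $g$.

Hence $\Gamma$ contracts the $C^0$ distance. Differentiating once gives
\[
\|D\Gamma e\|_{C^0}\le C+\tfrac12\|De\|_{C^0},\qquad
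|D\Gamma e|_{\delta}\le C(1+\|De\|_{C^0})^2+\tfrac34|De|_{\delta},
\]
where $|\cdot|_\delta$ is the H\"older seminorm. So the fixed section $E^s_f$ is bounded in $C^{1+\delta}$. It depends continuously on $f$ in $C^0$, and therefore in $C^1$.

This bundle is uniformly contracted, is $f$-invariant by uniqueness, and is integrable by the stable manifold theorem. Integrating it gives charts with the same regularity and continuity. Pulling back by a fixed iterate extends the foliation to a neighborhood of $\ov U$. For sequences, apply the same argument to $(x,n)\mapsto(f_nx,n+1)$.
\end{proof}

Let $\dist^s(x,y)$ be the least length of a leaf path in $\ov U$ from $x$ to $y$, or $\infty$ if there is none. The sets $\{\dist^s\le b\}$ are closed, and
\[
\dist^s(f^nx,f^ny)\le C\lambda^n\dist^s(x,y).
\]
The set $K=g(\ov U)$ is a compact neighborhood of $\Lambda$. Fix $a>0$ so small that the closed $2a$-neighborhood of $K$ lies in $U$ and
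\begin{equation}\label{eq:local}
x\in K,\quad\dist^s(x,y)\le2a\quad\Longrightarrow\quad\dist^s(x,y)\le2\dist(x,y).
\end{equation}

\subsection{The quotient Markov chain}\label{sec:chain}

Cover $\Lambda$ by small open sets $B_1,\dots,B_{i_0}\subset K$, each with a smooth $d$-dimensional disk in $K$ transverse to the leaves. We parametrize the disks by open balls $D_i\subset\RR^d$ with disjoint closures. This gives a map $\iota$ from $D=\bigcup D_i$ to $K$, which embeds each $\ov{D_i}$ transversally to the leaves.

If the $B_i$ are small, sliding along the leaves of $f$ defines submersions $\pi_i$ from a neighborhood of $\ov{B_i}$ into a fixed closed ball $D_i'\subset D_i$, with $\dist^s(x,\iota\pi_ix)\le a$. They are uniformly $C^{1+\delta}$ and converge in $C^1$ as $f\to g$. Put $D'=\bigcup D_i'$. Take smooth functions $\rho_i\ge0$, compactly supported in $B_i$, whose sum is at most $1$ and equals $1$ on a neighborhood $U_1$ of $\Lambda$.

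Let $N$ be an integer so large that, after shrinking $\cU$,
\begin{equation}\label{eq:N}
f^N(\ov U)\subset U_1,\qquad C\lambda^N\le\tfrac12,\qquad 4aC\lambda^N\max_i\|\rho_i\|_{\Lip}\le\frac1{2i_0}.
\end{equation}
Its value will be fixed in Section~\ref{sec:LY}. For a finite signed measure $\upsilon$ on $\ov U$ define
\[
\cQ\upsilon=\sum_i(\pi_i)_*\big(\rho_i\cdot f^N_*\upsilon\big),\qquad \cL=\cL_f=\cQ\circ\iota_* .
\]
Thus $\cL$ is the transfer operator of the Markov chain on $D'$ which jumps from $q$ to $\pi_i(f^N\iota q)$ with probability $\rho_i(f^N\iota q)$. The branches $\pi_if^N\iota$ are local diffeomorphisms. So $\cL$ acts on $L^1(D')$ as a positive operator preserving the integral.

Let $q_1$ have law $\cQ\delta_x$, and let $q_2,q_3,\dots$ follow the chain. Induction and \eqref{eq:N} give
\begin{equation}\label{eq:shadow}
\dist^s(f^{kN}x,\iota q_k)\le2a .
\end{equation}
Consequently, for $j\ge0$ and $k\ge1$,
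\begin{equation}\label{eq:compare}
\Big|\int\psi\circ f^{j+kN}d\upsilon-\int\psi\circ f^j\circ\iota\;d(\cL^{k-1}\cQ\upsilon)\Big|\le C\lambda^j\|\psi\|_{\Lip}\,|\upsilon|(M).
\end{equation}

The construction also applies to a sequence in $\cU$. Then $f^N$ stands for a composition of $N$ consecutive maps, and $\pi_i$ uses the foliation at the arrival time. We call the resulting operators $\cL$ \emph{admissible}. Both \eqref{eq:shadow} and \eqref{eq:compare} remain true, with powers replaced by compositions.

\subsection{Lifting invariant densities}

The entropy argument in the next lemma follows Ma\~n\'e's proof of Pesin's formula \cite{Ma}.

\begin{lemma}\label{le:lift}
Let $f\in\cU$ and $k\ge1$, and let $\nu$ be an absolutely continuous probability on $D'$ with $\cL^k\nu=\nu$. Then $f^{jkN}_*\iota_*\nu$ converges, as $j\to\infty$, to an $f^{kN}$-invariant probability $\mu$ which satisfies Pesin's formula. There is a coupling of $\mu$ and $\nu$ carried by $\{(x,q):\dist^s(x,\iota q)\le2a\}$.
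\end{lemma}

\begin{proof}
By \eqref{eq:compare} the sequence is Cauchy on Lipschitz functions, so it has an invariant limit. By \eqref{eq:shadow} each term has a coupling with $\nu$ as in the statement, and we take a weak limit.

For a compact set $Z\subset\Lambda_f$ put $Z^b=\{y:\dist^s(y,Z)\le b\}$. We claim that
\begin{equation}\label{eq:null}
\Leb(Z^b)=0\text{ for some }b>0\quad\Longrightarrow\quad\mu(Z)=0 .
\end{equation}
By Fubini's theorem, $Z$ projects to a null set of the transversal in each small foliation box. Holonomies are $C^1$, so $\iota^{-1}(Z^{2a})$ is null in $D$. The coupling gives $\mu(Z)\le\nu(\iota^{-1}Z^{2a})=0$.

In the rest of this proof we write $f$ for $f^{kN}$, and adjust $L$ and $\lambda$. Suppose that Pesin's formula fails. By Ruelle's inequality there are $\alpha,\epsilon>0$, with $e^{-\epsilon}>\lambda$, and an invariant set of positive measure on which $\chi^+>\alpha+2\epsilon$ and the ergodic components have entropy less than $\alpha$.

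Lyapunov charts provide a measurable function $\varrho>0$, with $\varrho(fx)\ge e^{-\epsilon}\varrho(x)$, such that the sets
\[
V_n(x)=\{y:\dist(f^jy,f^jx)\le\varrho(f^jx)\text{ for }0\le j\le n\}
\]
have volume at most $C(x)e^{-n(\chi^+(x)-\epsilon)}$. This standard bound is obtained by slicing the chart parallel to the unstable space and applying the graph transform; see \cite{Ma,LY}. Choose a subset $A$ of our invariant set, of positive measure, on which $\varrho\ge\varrho_0>0$ and $C(x)$ is bounded.

The first return time $n_A$ is integrable on $A$. By Ma\~n\'e's lemma \cite{Ma} there is therefore a countable partition of finite entropy whose atom through almost every $x\in A$ has diameter at most $\frac12\varrho_0(Le^\epsilon)^{-n_A(x)}$. Let $y$ have the same itinerary as such a typical $x\in A$ up to time $n$. Counting from the last visit to $A$, we get $\dist(f^jy,f^jx)\le\frac12\varrho(f^jx)$ for $j\le n$. Since $e^{-\epsilon}>\lambda$, it follows that $\{y\}^b\subset V_n(x)$ for a fixed $b>0$.

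By the Shannon--McMillan--Breiman and Egorov theorems, some compact set $Z\subset A$ of typical points, with $\mu(Z)>0$, has at most $e^{n\alpha}$ itineraries up to time $n$, for all large $n$. Hence $\Leb(Z^b)\le Ce^{-n\epsilon}$ for all large $n$. This contradicts \eqref{eq:null}.
\end{proof}

\section{The time-one map is virtually expanding}\label{sec:virtual}

This section concerns only $g$. Let $F_{i,n}=\pi_i\circ g^n\circ\iota$, defined at those $p\in D$ with $g^n\iota p\in B_i$. Following \cite{Ts23}, set
\[
\cB_n(s)=\sup_{i,\ q\in D_i,\ |\eta|=1}\ \sum_{F_{i,n}(p)=q}\frac1{|\det DF_{i,n}(p)|}\cdot\frac1{|DF_{i,n}(p)^{\mathsf T}\eta|^{2s}} .
\]

\begin{proposition}\label{pr:virtual}
There is $0<s<\delta$ such that $\cB_n(s)\to0$ as $n\to\infty$.
\end{proposition}

The proof occupies the whole section. We denote by $J_t$ the absolute value of the determinant of $DX^t$ acting on $\cN$, and put $J=J_1$.

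\subsection{Uniqueness of the equilibrium state}

\begin{lemma}\label{le:ergodic}
For every $t>0$ the measure $\mu_0$ is ergodic for $X^t$.
\end{lemma}

\begin{proof}
Otherwise the flow has a measurable eigenfunction: $|\phi|=1$ and $\phi\circ X^u=e^{i\omega u}\phi$ for all $u$, with $\omega\ne0$, on an invariant set of full measure. By Lusin's theorem $\phi$ is continuous on a compact set of measure greater than $1/2$. Two typical orbits visit this set simultaneously at arbitrarily large positive and negative times. Since $|\phi(X^ux)-\phi(X^ux')|$ does not depend on $u$, there is a flow-invariant set $G$ of full measure on which $\phi$ is constant along stable leaves and along unstable manifolds.

By the SRB property, for almost every $x\in G$ Lebesgue almost every $y\in W^u_{loc}(x)$ lies in $G$. Then $\phi(X^uy)=e^{i\omega u}\phi(x)$ almost everywhere on the transversal $\{X^uy:y\in W^u_{loc}(x),\ |u|\text{ small}\}$. So $\phi$ has a continuous version on this transversal, whose level set through $x$ is locally $W^u_{loc}(x)$.

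If two such points $x,x'$ lie on one leaf, the $C^1$ holonomy between their transversals preserves $\phi$ almost everywhere, and hence preserves the continuous versions. It thus sends a neighborhood of $x$ in $W^u_{loc}(x)$ into $W^u_{loc}(x')$. So $\mu_0$ is integrable, contrary to (H3).
\end{proof}

\begin{lemma}\label{le:pressure}
Let $t>0$ and let $\mu$ be an $X^t$-invariant probability on $\ov U$. Then $h_\mu(X^t)\le\int\log J_t\,d\mu$, and equality implies $\mu=\mu_0$.
\end{lemma}

\begin{proof}
The flow-invariant measure $\bar\mu=\frac1t\int_0^tX^u_*\mu\,du$ has the same entropy for $X^t$ as $\mu$, and gives $\log J_t$ the same integral. Consider one of its ergodic components.

If the component sits at an equilibrium, its entropy is zero, while $\log J_t>0$ there by sectional expansion. Otherwise \eqref{eq:oseledets} shows that the integral of $\log J_t$ is the sum of the positive exponents of $X^t$. The inequality is then Ruelle's, with equality only for an SRB measure.

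So the inequality holds, and equality gives $\bar\mu=\mu_0$ by (H2). By Lemma~\ref{le:ergodic}, $\mu_0$ is extremal among $X^t$-invariant probabilities. Hence $X^u_*\mu=\mu_0$ for almost every $u$, and $\mu=\mu_0$.
\end{proof}

\subsection{Itineraries of the inverse branches}

Fix $0<\epsilon_0<a/L$ with two properties. Every ball of radius $3\epsilon_0$ centered in $K$ lies in a foliation box whose plaques have leaf diameter at most $2a$. Distinct points of one disk $\iota(D_j)$ are at leaf distance greater than $2\epsilon_0$.

\begin{lemma}\label{le:itinerary}
Let $x,x'\in K$ satisfy $\dist(g^kx,g^kx')\le\epsilon_0$ for $0\le k\le n$, and $\dist^s(g^nx,g^nx')\le2a$. Then $\dist^s(x,x')\le2\epsilon_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:local} the leaf distance at time $n$ is at most $2\epsilon_0$. The preimage of a shortest leaf path has length at most $2L\epsilon_0\le2a$. It therefore stays in $U$ and is a leaf path. Now repeat at time $n-1$, and so on.
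\end{proof}

Fix indices $i,j$, a point $q\in D_i$ and a unit covector $\eta$. Put
\[
E=\{p\in\iota(D_j):g^np\in B_i,\ \pi_ig^np=q\},
\]
and for $p\in E$ and $0\le k\le n$ define
\[
\eta_k(p)=\eta\circ D(\pi_i\circ g^{n-k})(g^kp)\in\cN^*_{g^kp}.
\]
The points of $g^nE$ are within leaf distance $2a$ of each other, and the covectors $\eta_n(p)$ are parallel. So Lemma~\ref{le:itinerary} gives:
\begin{enumerate}
\item[(I1)] if the orbits of $p,p'\in E$ are $\epsilon_0$-close at times $k,\dots,n$, then $\dist^s(g^kp,g^kp')\le2\epsilon_0$ and $\eta_k(p),\eta_k(p')$ are parallel;
\item[(I2)] the set $E$ is $(n+1,\epsilon_0)$-separated.
\end{enumerate}
By Lemma~\ref{le:pressure} and the variational principle, the pressure of $-\log J$ for $g|K$ is at most zero. Thus (I2) yields, uniformly in $i,j,q$,
\begin{equation}\label{eq:total}
\sum_{p\in E}J_n(p)^{-1}\le e^{o(n)} .
\end{equation}

\subsection{The branches along which a covector does not grow}

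The following lemma is the heart of the paper.

\begin{lemma}\label{le:bad}
There is $\epsilon>0$ such that, for all large $n$ and all $i,j,q,\eta$,
\[
\sum_{p\in E,\ |\eta_0(p)|\le e^{\epsilon n}}J_n(p)^{-1}\le e^{-\epsilon n}.
\]
\end{lemma}

\begin{proof}
Suppose not. Then there are $\epsilon_l\to0$, $n_l\to\infty$ and choices of $i,j,q,\eta$ for which the corresponding sum $S_l$ exceeds $e^{-\epsilon_ln_l}$.

\smallskip\noindent\emph{Step 1: a limit measure.}
Let $\hat K$ be the compact bundle over $K$ of lines in $\cN^*$, and define
\[
\hat g(x,[\zeta])=(gx,[\zeta\circ Dg_x^{-1}]),\qquad
\kappa(x,[\zeta])=\log\frac{|\zeta|}{|\zeta\circ Dg_x^{-1}|}.
\]
Let $\omega_l$ be the probability giving mass $J_{n_l}(p)^{-1}/S_l$ to $(p,[\eta_0(p)])$, for each $p$ in the sum. Along a subsequence,
\[
\hat\mu_l=\frac1{n_l}\sum_{k=0}^{n_l-1}\hat g^k_*\omega_l
\]
converges to a $\hat g$-invariant probability $\hat\mu$. Its projection $\mu$ is carried by $\Lambda$.

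The Shannon entropy of $\omega_l$ is $H(\omega_l)=\log S_l+n_l\int\log J\,d\hat\mu_l$. The sum of $\kappa$ along each of our orbit segments is $\log(|\eta_0|/|\eta_{n_l}|)\le\epsilon_ln_l+C$. Therefore
\begin{equation}\label{eq:limit}
\liminf_l\frac{H(\omega_l)}{n_l}\ge\int\log J\,d\mu
\qquad\text{and}\qquad\int\kappa\,d\hat\mu\le0 .
\end{equation}

\smallskip\noindent\emph{Step 2: conditioning on the covector.}
Take a finite partition $\cP$ of $M$, of diameter less than $\epsilon_0$, with
\begin{equation}\label{eq:boundary}
\sum_{n\ge1}\mu\{x:\dist(x,\partial\cP)\le\lambda^{n/2}\}<\infty .
\end{equation}
The partition generated by finitely many small balls with Lebesgue typical radii has this property. In particular $\mu(\partial\cP)=0$. Write $\cP_k^{k'}$ for the itinerary at times $k,\dots,k'$, regarded also as a function on $\hat K$.

For each atom $P$ meeting $K$, choose a foliation box containing its $2\epsilon_0$-neighborhood, with plaques of leaf diameter at most $2a$ and projection $\pi_P$ to $\RR^d$. For $x\in P$ put
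\[
Z(x)=\pi_P(x),\qquad Y(x,[\zeta])=[\zeta'],\quad\text{where }\zeta=\zeta'\circ D\pi_P(x).
\]
By (I1), on the support of $\omega_l$ the itinerary $\cP_k^{n_l}$ determines $(Z,Y)\circ\hat g^k$. By (I2), $H(\omega_l)=H_{\omega_l}(\cP_0^{n_l})$.

Fix $\ell,\ell'\ge1$. For a probability $m$ on $\hat K$ consider the conditional entropy
\[
\Theta(m)=H_m\big(\cP_0^{\ell-1}\ \big|\ \cP_\ell^{\ell+\ell'},\ (Z,Y)\circ\hat g^\ell\big).
\]
Conditioning on less information increases entropy. So, for $0\le k\le n_l-\ell-\ell'$,
\[
H_{\omega_l}\big(\cP_k^{k+\ell-1}\mid\cP_{k+\ell}^{n_l}\big)\le\Theta(\hat g^k_*\omega_l).
\]
By the chain rule, the left-hand sides for $k$ in one residue class modulo $\ell$ add up to $H(\omega_l)$, with an error bounded independently of $l$. Summing over the classes and using the concavity of $\Theta$, we get
\[
\ell\,H(\omega_l)\le n_l\,\Theta(\hat\mu_l)+O(1).
\]

The function $\Theta$ is upper semicontinuous at $\hat\mu$. Indeed, all the variables involved are continuous $\hat\mu$-almost everywhere. Replacing $(Z,Y)$ by its position in a finite partition with null boundaries gives an upper bound for $\Theta$ which is continuous at $\hat\mu$. The infimum of these bounds at $\hat\mu$ is $\Theta(\hat\mu)$.

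Thus \eqref{eq:limit} gives $\ell\int\log J\,d\mu\le\Theta(\hat\mu)$. Let $\ell'\to\infty$, shift time by $\ell$, and put $\xi=(\cP_0^\infty,Z)$. We obtain
\begin{equation}\label{eq:chain}
\ell\int\log J\,d\mu\le H_{\hat\mu}(\cP_{-\ell}^{-1}\mid\xi,Y)\le H_{\hat\mu}(\cP_{-\ell}^{-1}\mid\xi)\le H_\mu(\cP_{-\ell}^{-1}\mid\cP_0^\infty)\le\ell\,h_\mu(g).
\end{equation}
By Lemma~\ref{le:pressure}, $\mu=\mu_0$ and all these inequalities are equalities. Equality in the second one, for every $\ell$, means that $Y$ and the past $\cP_{-\infty}^{-1}$ are conditionally independent given $\xi$.

\smallskip\noindent\emph{Step 3: the covector annihilates $E^u$.}
The backward Birkhoff average of $\kappa$ at $(x,[\zeta])$, with $|\zeta|=1$, is the limit of $\frac1n\log|\zeta\circ Dg^n(g^{-n}x)|$. For every nonzero $v\in T_xM$,
\[
|\zeta\circ Dg^n(g^{-n}x)|\ge|\zeta(v)|\,/\,|Dg^{-n}v| .
\]
If $\zeta$ does not vanish on $E^u_x$, the average is therefore positive. If it does, then $\zeta(X(x))\ne0$ by \eqref{eq:oseledets}, and $v=X(x)$ shows that the average is nonnegative. By \eqref{eq:limit}, $[\zeta]$ is $\hat\mu$-almost surely the annihilator of $E^s_x\oplus E^u_x$. In particular $Y$ is a function of $x$.

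\smallskip\noindent\emph{Step 4: integrability.}
Suppose that $x,x'\in\Lambda$ have the same $\xi$ and the same past. Then $\dist^s(x,x')\le2a$, and Lemma~\ref{le:itinerary} gives $\dist^s(g^{-n}x,g^{-n}x')\le2\epsilon_0$ for all $n$. Hence $x=x'$.

So $Y$ is a measurable function of $\xi$ and the past. Being conditionally independent of the past given $\xi$, it is almost surely a function of $\xi$ alone.

Let $G$ be a $g$-invariant set of full measure on which this holds. By \eqref{eq:boundary} and the Borel--Cantelli lemma, we may assume that each $x\in G$ satisfies $\dist(g^nx,\partial\cP)>\lambda^{n/2}$ for all large $n$. If $x,x'\in G$ lie on one leaf, then $g^nx$ and $g^nx'$ have the same $\xi$ for large $n$, and so the same $Y$. Their unstable spaces are thus parallel, and so are those of $x$ and $x'$. This contradicts (H3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:virtual}]
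Up to factors bounded independently of $n$, the terms in $\cB_n(s)$ are $J_n(p)^{-1}|\eta_0(p)|^{-2s}$. We always have $|\eta_0(p)|\ge C^{-1}L^{-n}$. Using \eqref{eq:total} for the terms with $|\eta_0(p)|>e^{\epsilon n}$ and Lemma~\ref{le:bad} for the others, we find
\[
\cB_n(s)\le Ce^{-2s\epsilon n+o(n)}+CL^{2sn}e^{-\epsilon n}.
\]
Any $0<s<\min\{\delta,\epsilon/(2\log L)\}$ will do.
\end{proof}

\section{The perturbed maps mix exponentially}\label{sec:mixing}

Fix $s$ as in Proposition~\ref{pr:virtual}. For a function $h$ on $\RR^d$ let
\[
[h]^2=\iint\frac{|h(x)-h(y)|^2}{|x-y|^{d+2s}}\,dx\,dy=c_{d,s}\int|\eta|^{2s}|\hat h(\eta)|^2\,d\eta .
\]
Let $\cH$ be the space of functions in $H^s(\RR^d)$ supported in $D'$, with norm $\|h\|=[h]+\|h\|_{L^1}$. Splitting the Fourier integral at a large radius gives, for every $\epsilon>0$,
\begin{equation}\label{eq:interp}
\|h\|_{L^2}\le\epsilon[h]+C_\epsilon\|h\|_{L^1}.
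\end{equation}
So $\|\cdot\|$ is equivalent to the $H^s$ norm. The inclusion $\cH\subset L^1(D')$ is compact and dense.

\subsection{The Lasota--Yorke inequality}\label{sec:LY}

The next result is a version of the estimate in \cite{Ts23} for weighted $C^{1+\delta}$ branches.

\begin{proposition}\label{pr:LY}
If $N$ is large and then $\cU$ is small, every admissible operator satisfies
\[
[\cL h]\le\tfrac12[h]+C\|h\|_{L^1},\qquad h\in\cH .
\]
Moreover $\|\cL-\cL_g\|_{\cH\to L^1}\to0$ uniformly as $\cU$ shrinks to $g$.
\end{proposition}

\begin{proof}
Let $u_k$ be finitely many bounded $\delta$-H\"older functions. Write
\[
u(x)h(x)-u(y)h(y)=u(x)\big(h(x)-h(y)\big)+\big(u(x)-u(y)\big)h(y).
\]
Since $s<\delta$, this identity and the Cauchy--Schwarz inequality give
\begin{align}
\sum_k[u_kh]^2&\le2\Big\|\sum_ku_k^2\Big\|_\infty[h]^2+C\|h\|_{L^2}^2,\label{eq:split}\\
\Big[\sum_ku_kh_k\Big]^2&\le2\Big\|\sum_ku_k^2\Big\|_\infty\sum_k[h_k]^2+C\sum_k\|h_k\|_{L^2}^2.\label{eq:glue}
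\end{align}
Here $C$ depends on the number of functions and on their H\"older norms. In this proof $C_d$ denotes constants that depend only on $d$, and in particular not on $N$.

Put $F_i=\pi_if^N\iota$ and $w_i=\vartheta\cdot\rho_i\circ f^N\circ\iota$, where $0\le\vartheta\le1$ is smooth, compactly supported in $D$ and equal to $1$ on $D'$. Then $\cL h=\sum_i(F_i)_*(w_ih)$ and $\sum w_i\le1$. Let $K_i=\supp\vartheta\cap(f^N\iota)^{-1}(\supp\rho_i)$.

\smallskip\noindent\emph{Localization.}
First take $f=g$ and $q\in D_i'$. For each of the finitely many $p\in K_i\cap F_i^{-1}(q)$ put $A_p=DF_i(p)$. Choose disjoint open balls $O_p$ centered at these points such that $\|A_p^{-1}DF_i-I\|<1/10$ on the closed balls of twice the radius. By compactness there is a ball $V\subset D_i$ around $q$ with $K_i\cap F_i^{-1}(\ov V)\subset\bigcup_pO_p$.

Cover $D'$ by finitely many such balls $V_\alpha$. The two properties just stated persist for all admissible operators when $\cU$ is small, with the same $V_\alpha$, $O_p$ and $A_p$. Take smooth $\chi_\alpha$, compactly supported in $V_\alpha$, with $\sum\chi_\alpha^2\le1$ and equality on $D'$.

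Using a cutoff, extend $A_p^{-1}F_i|O_p$ to a diffeomorphism $\Phi_p$ of $\RR^d$ with $\|D\Phi_p-I\|\le1/2$. Then
\begin{equation}\label{eq:localform}
\begin{gathered}
\chi_\alpha\cL h=\sum_p(A_p)_*v_{\alpha,p},\qquad v_{\alpha,p}=(u_{\alpha,p}h)\circ\Phi_p^{-1},\\
u_{\alpha,p}=\frac{1_{O_p}\,w_i\cdot(\chi_\alpha\circ F_i)}{|\det D\Phi_p|},
\end{gathered}
\end{equation}
where $p$ runs over the points attached to $V_\alpha$. Each $u_{\alpha,p}$ has compact support in $O_p$ and uniformly bounded $C^\delta$ norm. Also $\sum_{\alpha,p}u_{\alpha,p}^2\le4^d$. A change of variables in the double integral gives $[v_{\alpha,p}]\le C_d[u_{\alpha,p}h]$. So by \eqref{eq:split},
\begin{equation}\label{eq:pieces}
\sum_{\alpha,p}[v_{\alpha,p}]^2\le C_d[h]^2+C\|h\|_{L^2}^2 .
\end{equation}

\smallskip\noindent\emph{The linear estimate.}
The Fourier transform of $(A_p)_*v$ is $\hat v(A_p^{\mathsf T}\eta)$. By the Cauchy--Schwarz inequality,
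\begin{align*}
|\eta|^{2s}\Big|\sum_p\hat v_{\alpha,p}(A_p^{\mathsf T}\eta)\Big|^2
&\le\Big(\sum_p\frac{|\eta|^{2s}}{|\det A_p|\,|A_p^{\mathsf T}\eta|^{2s}}\Big)\\
&\qquad\times\sum_p|\det A_p|\,|A_p^{\mathsf T}\eta|^{2s}\,|\hat v_{\alpha,p}(A_p^{\mathsf T}\eta)|^2 .
\end{align*}
The first factor is at most $\cB_N(s)$. Integration in $\eta$ gives $[\chi_\alpha\cL h]^2\le\cB_N(s)\sum_p[v_{\alpha,p}]^2$.

Now apply \eqref{eq:glue} to $\cL h=\sum\chi_\alpha\cdot\chi_\alpha\cL h$. Since \eqref{eq:localform} shows that $\cL$ is bounded on $L^2$, we get from \eqref{eq:pieces}
\[
[\cL h]^2\le C_d\,\cB_N(s)[h]^2+C\|h\|_{L^2}^2 .
\]
Fix $N$ satisfying \eqref{eq:N} and $C_d\cB_N(s)\le1/16$. The first assertion follows from \eqref{eq:interp}.

For the second, \eqref{eq:localform} and the $C^1$ convergence of the branches give $\cL h\to\cL_gh$ in $L^1$ for continuous $h$. These operators are contractions of $L^1$, so they converge uniformly on compact subsets of $L^1$. The unit ball of $\cH$ is relatively compact there.
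\end{proof}

\subsection{The uniform spectral gap}

Iterating Proposition~\ref{pr:LY}, we find $C_1$ such that all admissible operators satisfy
\begin{equation}\label{eq:iterated}
\|\cL_k\cdots\cL_1h\|\le2^{-k}\|h\|+C_1\|h\|_{L^1}.
\end{equation}
Let $\cH_0\subset\cH$ consist of the functions with integral zero.

\begin{lemma}\label{le:gap}
The spectral radius of $\cL_g$ on $\cH_0$ is less than one.
\end{lemma}

\begin{proof}
By \eqref{eq:iterated} and Hennion's theorem \cite{He}, $\cL_g$ has bounded powers and essential spectral radius at most $1/2$.

Its eigenvalues of modulus one are roots of unity, by the usual argument for Markov operators. If $h$ is an eigenfunction for such an eigenvalue $z$, then $|h|(h/|h|)^j$ is an eigenfunction in $L^1$ for $z^j$. As $\cH$ is dense in $L^1$, each $z^j$ is then one of the finitely many unimodular eigenvalues on $\cH$.

If the lemma fails, we thus have $\cL_g^kh=h$ for some $k\ge1$ and some real $h\in\cH_0\setminus\{0\}$. The positive and negative parts of $h$ are also fixed. Normalizing them gives mutually singular, absolutely continuous probabilities $\nu^\pm$ fixed by $\cL_g^k$.

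Their lifts from Lemma~\ref{le:lift} satisfy Pesin's formula, so their entropies are at least the respective integrals of $\log J_{kN}$. By Lemma~\ref{le:pressure} both lifts equal $\mu_0$. Gluing the two couplings over $\mu_0$, we couple $\nu^+$ and $\nu^-$ so that $\dist^s(\iota q^+,\iota q^-)\le4a$.

For each such pair there is $i$ with $\rho_i(g^N\iota q^+)\ge1/i_0$. By \eqref{eq:N}, $\rho_i\ge1/(2i_0)$ along a leaf path from $g^N\iota q^+$ to $g^N\iota q^-$. So $q^+$ and $q^-$ jump to one and the same point of $D_i'$, each with probability at least $1/(2i_0)$. It follows that $\cL_g\nu^+$ and $\cL_g\nu^-$ dominate a common nonzero measure. Then so do $\nu^\pm=\cL_g^k\nu^\pm$, a contradiction.
\end{proof}

The passage to nearby operators is the standard argument of \cite{KL,CR}.

\begin{proposition}\label{pr:gap}
If $\cU$ is small, there is $\theta_0<1$ such that $\|\cL_k\cdots\cL_1h\|\le C\theta_0^k\|h\|$ for all $h\in\cH_0$ and all admissible $\cL_1,\dots,\cL_k$.
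\end{proposition}

\begin{proof}
Let $\Delta$ be the supremum of $\|\cL-\cL_g\|_{\cH\to L^1}$ over admissible $\cL$. By \eqref{eq:iterated} and a telescoping sum,
\[
\|\cL_{2k}\cdots\cL_1h\|\le2^{-k}(1+C_1)\|h\|+C_1\|\cL_g^kh\|_{L^1}+C_1(1+C_1)k\Delta\|h\| .
\]
Choose $k$ large, using Lemma~\ref{le:gap}, and then $\cU$ small. The right-hand side is then at most $\frac12\|h\|$ on $\cH_0$. Since $\cH_0$ is invariant, we can iterate.
\end{proof}

\subsection{The physical measure}

We now prove Theorem~\ref{thm:B}.

\subsubsection{Loss of memory}

Consider measures $\upsilon=\vfi\Leb+\iota_*h$, where $\vfi$ is Lipschitz and vanishes outside $U$, and $h\in\cH$. A $C^{1+\delta}$ submersion sends compactly supported Lipschitz densities to $C^\delta$ densities. Hence
\[
\|\cQ\upsilon\|\le C(\|\vfi\|_{\Lip}+\|h\|).
\]
Apply \eqref{eq:compare} with $n=j+kN$ and $k=\lfloor n/(2N)\rfloor$, and then Proposition~\ref{pr:gap}. We obtain $\theta<1$ such that
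\begin{equation}\label{eq:memory}
\upsilon(M)=0\quad\Longrightarrow\quad\Big|\int\psi\circ f^n\,d\upsilon\Big|\le C\theta^n\|\psi\|_{\Lip}(\|\vfi\|_{\Lip}+\|h\|).
\end{equation}
Here $f^n$ may be any composition of $n$ maps from $\cU$.

Fix a probability $\upsilon_0$ with Lipschitz density vanishing outside $U$. Given a sequence $(f_n)$, apply \eqref{eq:memory} to $(f_{m-1})_*\upsilon_0-\upsilon_0$. It shows that $(f_{n-1}\circ\dots\circ f_m)_*\upsilon_0$ converges, as $m\to-\infty$, to a probability $\mu^{(n)}$, with error $C\theta^{n-m}$ on Lipschitz functions. The limits satisfy $(f_n)_*\mu^{(n)}=\mu^{(n+1)}$. Applying \eqref{eq:memory} to $\upsilon-\upsilon(M)\upsilon_0$ proves the last assertion of Theorem~\ref{thm:B}.

For a constant sequence we get an invariant probability $\mu_f$ on $\Lambda_f$ such that
\begin{equation}\label{eq:converge}
\Big|\int\psi\circ f^n\,d\upsilon-\upsilon(M)\int\psi\,d\mu_f\Big|\le C\theta^n\|\psi\|_{\Lip}(\|\vfi\|_{\Lip}+\|h\|).
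\end{equation}
This contains \eqref{eq:equilibrium}. It also shows that $\int\psi\,d\mu_f$ is a uniform limit of continuous functions of $f$, which is item (3).

\subsubsection{The SRB property}

By Proposition~\ref{pr:gap}, the iterates under $\cL_f$ of any probability density in $\cH$ converge to the same fixed density $h_f$, and $\|h_f\|\le C$. By \eqref{eq:converge}, the lift of $h_f$ in Lemma~\ref{le:lift} is $\mu_f$. So $\mu_f$ satisfies Pesin's formula.

Some iterate of $g$ expands volume on $\cN$ over $\Lambda$, and this persists for $f$ over $\Lambda_f$. Thus $\chi^+>0$ almost everywhere, and $\mu_f$ is an SRB measure.

\subsubsection{Decay of correlations}

Let $\|\vfi\|_{\Lip},\|\psi\|_{\Lip}\le1$. The function $\vfi\cdot\psi\circ f^n$ is Lipschitz for $\dist^s$, uniformly in $n$. By invariance and the coupling of Lemma~\ref{le:lift}, for every $k\ge0$,
\[
\int\vfi\cdot\psi\circ f^n\,d\mu_f=\int(\psi\circ f^{n+k}\circ\iota)\,h_k+O(\lambda^k),\qquad h_k=(\vfi\circ f^k\circ\iota)\,h_f .
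\]
In the same way $\int h_k=\int\vfi\,d\mu_f+O(\lambda^k)$. Since $\|h_k\|\le CL^k$, estimate \eqref{eq:converge} bounds the correlation by $C(\lambda^k+L^k\theta^n)$. Taking $k$ to be a small fixed fraction of $n$ and increasing $\theta$, we complete item (2). In particular $\mu_f$ is mixing.

\subsubsection{The basin}

Let $B$ be the basin of $\mu_f$ in $\ov U$. Membership in $B$ is unchanged by applying $f$ or by moving along a leaf. By ergodicity $\mu_f(B)=1$, so the coupling gives $\int_{\iota^{-1}B}h_f=1$. If $\upsilon$ is a probability with Lipschitz density vanishing outside $U$, then \eqref{eq:shadow} yields
\[
\upsilon(B)=\int_{\iota^{-1}B}\cL_f^k\cQ\upsilon\xrightarrow[k\to\infty]{}\int_{\iota^{-1}B}h_f=1 .
\]
Hence $\Leb(U\setminus B)=0$. This finishes item (1) and the proof of Theorem~\ref{thm:B}.

\section{The Lorenz attractor is robustly mixing}\label{sec:lorenz}

Let $\Lambda$ be a Lorenz attractor satisfying (H1), and let $g=X^1$ as before.

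As in \cite{AV}, we slide $\Sigma$ along the flow, keeping the curve $c$ fixed, so that each $\Sigma_x$ lies in a stable leaf. The return time changes by a bounded coboundary and becomes a function $r(x)$. It is $C^1$ on $[-1,1]\setminus\{0\}$ because the foliation is $C^1$. Writing $r_m=\sum_{k<m}r\circ T^k$, we have, for some $c_1>0$,
\[
X^{r(x)}(\Sigma_x)\subset\Sigma_{T(x)},\qquad \lim_{x\to0}r(x)=+\infty,\qquad r_m\ge2c_1m-C .
\]

Replace $U$ by $X^{-t}(U)$ with $t$ large, so that it contains $X^u(\Sigma)$ for $|u|\le3$. This does not change $\Lambda_f$ for $f$ near $g$. The map
\[
\Psi(x,t)=X^t(c(x))
\]
is an immersion transverse to the leaves. The points $\Psi(x,t+r_m(x))$ and $\Psi(T^mx,t)$ lie on the same leaf segment $X^t(\Sigma_{T^mx})$.

\subsection{The equilibrium forces non-integrability}

The unbounded return time is used in a similar way in \cite{LMP,AMV}.

\begin{lemma}\label{le:nonint}
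The attractor $\Lambda$ satisfies (H3).
\end{lemma}

\begin{proof}
Suppose that $\mu_0$ is integrable, with $G$ flow-invariant. Let $I_G$ be the set of $x$ such that the leaf through $c(x)$ meets $G$. For $x\in I_G$, transport $E^u$ from a point of $G$ on this leaf to $c(x)$. In the coordinates $\Psi$ we get a line different from the flow direction, say $\{dt=A(x)\,dx\}$. By integrability $A(x)$ does not depend on the chosen point.

The flow preserves $E^u$, so the map $(x,t)\mapsto(Tx,t-r(x))$ preserves these lines. That is, for $x\in I_G\setminus\{0\}$ we have $Tx\in I_G$ and
\begin{equation}\label{eq:slope}
A(Tx)\,T'(x)=A(x)-r'(x).
\end{equation}

By the SRB property there is a local unstable curve almost every point of which lies in $G$. Flow a short piece of it to $\Sigma$ and project it along the leaves. We get a $C^1$ graph $t=v(x)$ over an open interval, on which $A=v'$ almost everywhere. By (L3) and \eqref{eq:slope}, $A$ is therefore defined almost everywhere on $(-1,1)$, and agrees almost everywhere with a continuous function there.

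Let $u$ be a primitive of this function. By \eqref{eq:slope}, $u\circ T-u+r$ is constant on $(-1,0)$ and on $(0,1)$. Letting $x\to0^-$, we find that $u(y)\to-\infty$ as $y\to1$. Letting $x\to1$ and using $T(1)\in(-1,1)$, we find that $u$ has a finite limit at $1$. This is a contradiction.
\end{proof}

By Remark~\ref{rmk:classical} and Theorem~\ref{thm:B}, items (1)--(3) of Theorem~\ref{thm:A} hold. We fix their constant $\theta$. It remains to prove, after shrinking $\cU$, that $S_f:=\supp\mu_f$ equals $\Lambda_f$.

\subsection{A family of inverse branches with large weight}

By (L1) there are compact intervals $I_0\subset\operatorname{int}I_1$ and $I_1\subset(-1,1)$ with
\begin{equation}\label{eq:I0}
0\in I_0\qquad\text{and}\qquad T([-1,1]\setminus I_0)\subset I_0 .
\end{equation}
Put $R=I_1\times[-1,1]$.

\begin{lemma}\label{le:branches}
There is $c_2>0$ such that the following holds for every $n_0\ge1$. There are finitely many integers $n_j\ge n_0$, continuous functions $w_j\ge0$ on $\RR^2$ supported in $R$ with $\sum w_j\le1$, and $b_0>0$. For every $f$ close enough to $g$ there are local diffeomorphisms $F_j$, defined near $\supp w_j$, such that
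\[
\dist^s\big(f^{n_j}\Psi(z),\Psi(F_jz)\big)\le b_0\ \text{ on }\supp w_j,\qquad
\sum_j(F_j)_*w_j\ge c_2\ \text{ on }R .
\]
\end{lemma}

\begin{proof}
Let $P$ be the transfer operator of $T$ for Lebesgue measure. Keller \cite{Ke} proved that under (L2) the operator $P$ is quasi-compact, with bounded powers, on a space that contains the Lipschitz functions and embeds in $L^\infty$. Take a nonzero Lipschitz function $0\le\beta_0\le1$ supported in $I_1$. Then the averages
\[
\frac1{m_0}\sum_{m=m_0}^{2m_0-1}P^m\beta_0
\]
converge in $L^\infty$ to a nonzero invariant density $\bar h$.

By (L1) and (L2), $P$ preserves the continuous functions vanishing at $\pm1$. So the convergence is uniform and $\bar h$ is continuous. Since $\bar h(T^mx)\ge\bar h(x)/(T^m)'(x)$, property (L3) shows that $\bar h>0$ on $(-1,1)$. Thus the averages are at least some $c_0>0$ on $I_1$, for all large $m_0$.

Let $\beta_1(t)=\max\{0,1-|t|\}$, so that $\sum_{n\in\ZZ}\beta_1(t+n)=1$. Let $0\le\beta_2\le1$ be continuous, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For $m_0\le m<2m_0$ and $n\in\ZZ$ define
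\begin{align*}
F_{m,n}(x,t)&=\big(T^mx,\ t+n-r_m(x)\big),\\
w_{m,n}(x,t)&=\frac1{4m_0}\,\beta_0(x)\,\vartheta_m(x)\,\beta_1(t)\,\beta_2\big(t+n-r_m(x)\big).
\end{align*}
Here $0\le\vartheta_m\le1$ is continuous, vanishes near the finitely many points where $T^m$ is undefined, and equals $1$ outside a very small neighborhood of them.

We have $\sum w_{m,n}\le1$. Only finitely many weights are nonzero, and for these $n\ge c_1m_0\ge n_0$ if $m_0$ is large. Summing first over $n$,
\[
\sum_{m,n}(F_{m,n})_*w_{m,n}\,(y,t)=\frac{\beta_2(t)}{4m_0}\sum_mP^m(\beta_0\vartheta_m)(y).
\]
Since $1/(T^m)'$ tends to zero at the points where $T^m$ is undefined, we can choose the $\vartheta_m$ so that this is at least $c_0/5$ on $R$.

For $z\in\supp w_{m,n}$, the points $g^n\Psi(z)$ and $\Psi(F_{m,n}z)$ are joined by a leaf path of bounded length in $U$. Thus $F_{m,n}$ is $g^n$ followed by a holonomy, read in the coordinates $\Psi$. By Proposition~\ref{pr:foliation} the same construction for $f$ gives maps that converge to $F_{m,n}$ in $C^1$ as $f\to g$. The push-forwards of the fixed weights converge uniformly. The lemma follows with $c_2=c_0/6$.
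\end{proof}

\subsection{The support of the physical measure}

We apply Lemma~\ref{le:branches} with $n_0$ so large that
\begin{equation}\label{eq:n0}
\theta^{n_0}<c_2 .
\end{equation}

\begin{lemma}\label{le:support}
There is $b$ such that $\dist^s(\Psi(z),S_f)\le b$ for all $z\in R$ and all $f$ close to $g$.
\end{lemma}

\begin{proof}
Define $\cK\phi=\sum_jw_j\cdot\phi\circ F_j$. Then $\cK1\le1$, and $\int_R\cK\phi\ge c_2\int_R\phi$ for $\phi\ge0$. So for every compact $B\subset R$ and every $k\ge1$,
\begin{equation}\label{eq:lower}
\operatorname{area}\{\cK^k1_B>0\}\ge c_2^k\operatorname{area}(B).
\end{equation}

If $\cK^k1_B(z)>0$, then some composition of $k$ branches takes $z$ into $B$. The successive displacements along leaves are contracted by the later iterates, so they add up to at most $b_1=Cb_0/(1-\lambda)$. Hence $z$ belongs to
\[
R_n=\{z\in R:\dist^s(f^n\Psi(z),\Psi(B))\le b_1\}
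\]
for some $n\ge kn_0$.

Put $b=b_1+1$ and suppose that the conclusion fails at some point of $R$. As $\{\dist^s\le b\}$ is closed, it fails on a compact set $B\subset R$ of positive area. The compact set $W=\{y:\dist^s(y,\Psi(B))\le b\}$ is then disjoint from $S_f$.

Thicken $\Psi(R_n)$ by leaf segments of a small fixed length. Since $\Psi$ is an immersion transverse to a $C^1$ foliation, the resulting set has volume at least $C^{-1}\operatorname{area}(R_n)$. It lies in a fixed compact subset of $U$, and $f^n$ maps it into $W$.

Apply \eqref{eq:equilibrium} with $\vfi,\psi\ge0$, where $\vfi=1$ on that compact subset, $\psi=1$ on $W$ and $\psi=0$ on $S_f$. We get $\operatorname{area}(R_n)\le C_W\theta^n$, with $C_W$ independent of $n$. Together with \eqref{eq:lower} this gives
\[
c_2^k\operatorname{area}(B)\le\sum_{n\ge kn_0}C_W\theta^n=\frac{C_W}{1-\theta}\,\theta^{kn_0}.
\]
For large $k$ this contradicts \eqref{eq:n0}.
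\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:A}]
Let $V_0$ be the union of the segments $X^t(\Sigma_x)$ with $x\in I_0$ and $|t|\le1/2$. By \eqref{eq:I0}, every $g$-orbit in $\Lambda\setminus\{\sigma\}$ meets this compact set.

Each point of $V_0$ is joined by a leaf path of bounded length to $\Psi(\operatorname{int}R)$. By transversality and Proposition~\ref{pr:foliation}, the same holds on an open set $V\supset V_0$, for the foliation of every $f$ close to $g$. By Lemma~\ref{le:support} there is then $b'$ with
\begin{equation}\label{eq:V}
\dist^s(y,S_f)\le b'\qquad\text{for all }y\in V .
\end{equation}

The maximal $g$-invariant subset of $\ov U\setminus V$ is contained in $\{\sigma\}$. Maximal invariant sets vary upper semicontinuously, and $\sigma$ is hyperbolic. So for $f$ close to $g$ the maximal $f$-invariant subset of $\ov U\setminus V$ is contained in $\{\sigma_f\}$, where $\sigma_f$ is the continuation of $\sigma$.

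Let $x\in\Lambda_f$. If $f^{-n}x\in V$ for infinitely many $n\ge0$, then \eqref{eq:V} and the invariance of $S_f$ give $\dist(x,S_f)\le C\lambda^nb'$ for these $n$. Hence $x\in S_f$.

Otherwise the $\alpha$-limit set of $x$ is $\{\sigma_f\}$, that is, $x\in W^u(\sigma_f)$. The curve $c(I_1)$ crosses $W^s(\sigma)$ transversally at $c(0)$, so it also crosses $W^s(\sigma_f)$ transversally. By the inclination lemma, $x$ is a limit of points $x_n\in f^n(c(I_1))$ with $n\to\infty$. By Lemma~\ref{le:support}, $\dist(x_n,S_f)\le C\lambda^nb$. Again $x\in S_f$.

Thus $S_f=\Lambda_f$. A map with a mixing invariant measure of full support is topologically mixing, and item (4) is proved.
\end{proof}

\end{document}
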